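\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{cor1}{Corollary 1}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newtheorem*{remark*}{Remark}
\DeclareMathOperator{\as}{asdim}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\wt}{wt}
\newcommand{\FS}{\mathcal{S}_n}
\newcommand{\sU}{\mathcal{U}}

\title{The asymptotic dimension of the free splitting complex is finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65 (primary), 20F69, 20E05, 20E08 (secondary)}

\begin{document}

\begin{abstract}
We prove that the free splitting complex of a free group of rank $n$
has asymptotic dimension less than $18n^2$. The tight geodesics used by
Bell and Fujiwara for the curve graph are replaced by a chain condition
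on folding paths. The proof also gives a quadratic bound for every
hyperbolic graph onto which the free splitting complex maps preserving
alignment. It follows that the free splitting complex has property
$A_1$, has finite-dimensional boundary, and embeds quasi-isometrically
in a finite product of trees.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $X$ has \emph{asymptotic dimension} at most $m$, written
$\as X\le m$, if for each $r$ it has a uniformly bounded cover such that
every $r$-ball meets at most $m+1$ members. This quasi-isometry
invariant is due to Gromov \cite{Gr}. It is finite for hyperbolic
groups, but it can be infinite for a hyperbolic graph that is not
locally finite.

Bell and Fujiwara \cite{BeF} proved that it is finite for the curve
graph of a surface, using Bowditch's finiteness theorem for tight
geodesics \cite{Bo}. Their result is a main ingredient in the proof that
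mapping class groups have finite asymptotic dimension \cite{BBF}. Webb
\cite{We} made the bound effective, Bestvina and Bromberg \cite{BB} made
it linear, and Fujiwara and Schleimer \cite{FS} gave quadratic bounds
for arc graphs and disk graphs.

For $\Out(F_n)$, several hyperbolic graphs play the part of the curve
graph. The largest of the standard ones is the \emph{free splitting
complex} $\FS$, also known as the sphere complex. Handel and Mosher
\cite{HM1} proved that it is hyperbolic. Bestvina and Bromberg name the
extension of the Bell--Fujiwara theorem to these graphs as the main
motivation for \cite{BB}, and point out that tight geodesics do not seem
to carry over. Bestvina, Horbez and Wade \cite{BHW} bounded the
topological dimension of the boundaries of several quotients of $\FS$.
We prove the following, where
\[N=(3n-2)(6n-5).\]

\begin{cor1}
Let $n\ge3$. Then $\as\FS\le N$. Moreover $\FS$ embeds
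quasi-isometrically in a product of $N$ trees, and
$\dim\partial\FS\le N-1$.
\end{cor1}

For $n=2$ the complex is quasi-isometric to the Farey graph, which has
asymptotic dimension one.

The argument treats $\FS$ and its quotients together. An \emph{aligned
quotient} of $\FS$ is a hyperbolic graph $Y$ with a Lipschitz, coarsely
surjective map $\pi$ from the vertices of $\FS$ to those of $Y$, such
that the image of every geodesic is at uniformly bounded Hausdorff
distance from a geodesic with the same endpoints. Examples are $\FS$
itself and the cyclic splitting, free factor and co-surface graphs.
Curve graphs of once-punctured surfaces are examples too. In Section 3
we introduce a boundedness condition, property $B_N$, and our main
theorem verifies it.

\begin{thm3}
Let $n\ge3$. Every aligned quotient $Y$ of $\FS$ has property $B_N$. In
particular $\as Y\le 2N-1$.
\end{thm3}

Here is the idea. Fold a distant splitting onto the Cayley tree. The
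edges of the intermediate trees spell words, which we call tiles. We
show that, up to a bounded shift of level, these words depend only on
the direction of the folding path in $Y$. Now consider all suitably
normalized trees, at a given distance from the base point, that carry
the tiles of level $k$. This set shrinks as $k$ grows, and a chain
condition forces it to be constant on one of boundedly many intervals.
There it is \emph{exactly} the same for nearby paths. Its least element,
in a fixed well-ordering, does the work of a vertex on a tight geodesic.

The one substantial result used in the proof of Theorem 3 is the
Handel--Mosher theorem that $\FS$ is hyperbolic and that folding paths
follow geodesics. Several ideas are borrowed as well.
Lemma \ref{comb} is the combing construction of \cite{HM1}.
Lemma \ref{full} is a form of Handel and Mosher's Two Over All Theorem,
and Proposition \ref{cross} is an extension of their Strong Two Over All
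Theorem to balls of any radius (see \cite{HM3}); we give direct proofs.
The comparison of legal and illegal segments in Proposition \ref{locate}
is in the spirit of Bestvina and Feighn \cite{BF1}. Our use of carrying
is modeled on the train track arguments of \cite{MM,Ga,BB}.

Sections 4 and 5 study tiles, Section 6 proves the chain condition, and
Section 7 proves Theorem 3. Consequences, including property $A_1$, are
in Section 8. We do not determine the exact dimension; this and other
questions are in the last section.

\section{Preliminaries}

Throughout, $F$ is a free group of rank $n\ge3$. A \emph{splitting} is a
simplicial tree, other than a point, with a minimal action of $F$
without inversions and with trivial edge stabilizers. It is
\emph{proper} if the action is free. Vertices of valence two are
allowed. The other vertices are \emph{natural}, and they cut the tree
into \emph{natural edges}. There are at most $2n-2$ orbits of natural
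vertices and at most $3n-3$ orbits of natural edges. In a proper
splitting the second number exceeds the first by $n-1$. A cocompact
$F$-tree without leaves is minimal.

A \emph{collapse} of a splitting is a splitting obtained by shrinking
each component of an invariant subforest to a point. Every splitting is
a collapse of a proper one. We take $\FS$ to be the graph whose vertices
are splittings up to equivariant homeomorphism, two being adjacent when
one is a collapse of the other. This is the $1$-skeleton of the
barycentric subdivision of the free splitting complex. Its metric is
$d$. A \emph{sphere} is a splitting with one orbit of natural edges, and
a sphere \emph{of} $S$ is one that is a collapse of $S$.

A \emph{segment} is a finite embedded edge path. It is \emph{full} if it
contains a translate of every natural edge, and \emph{$m$-full} if it is
a concatenation of $m$ full segments.

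An oriented edge $e$ of a splitting divides $\partial F$ into two clopen
sets $e^-$ and $e^+$, the ends behind and ahead of it. These do not
change when other edges are collapsed. If a segment $\alpha$ has first
edge $a$ and last edge $b$, put $\alpha^-=a^-$ and $\alpha^+=b^+$. We
say that $\alpha$ \emph{crosses} a sphere $s$ if $\alpha^-\subset e^-$
and $\alpha^+\subset e^+$ for some oriented edge $e$ of $s$. Here $s$
need not be related to the tree containing $\alpha$. If $\alpha$ crosses
$s$, so does any segment containing a translate of $\alpha$.

Let $f:S\to T$ be an equivariant simplicial map of splittings that sends
edges to edges. A \emph{gate} is a maximal set of edges at a vertex with
the same image, and two edges in one gate form an \emph{illegal turn}.
The map is \emph{foldable} if there are at least two gates at every
vertex. A path is \emph{legal} if $f$ is injective on it. For a foldable
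map, every edge extends to a legal line and every natural edge is legal.
The image of a natural edge is a \emph{tile} of $f$.

If a foldable map is a composition of two equivariant simplicial
surjections of trees, then the middle tree is a splitting and both
factors are foldable. Identifying the two edges of an illegal turn,
equivariantly, is a \emph{fold}. It lowers the number of orbits of edges
by one and moves a distance at most $2$ in $\FS$. So a foldable map is a
finite composition of folds, and the sequence of trees is called a
\emph{folding path}.

\begin{thm}[Handel--Mosher]\label{HM}
The graph $\FS$ is hyperbolic. Every folding path is within a Hausdorff
distance depending only on $n$ of a geodesic with the same endpoints.
\end{thm}

This is proved in \cite{HM1} for maps with three gates at natural
vertices. For the version with two gates see \cite[Appendix A]{BF2} or
\cite{HM2}. The next three lemmas are standard.

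\begin{lemma}\label{exist}
If $S$ and $T$ are proper, then some proper collapse of $S$, suitably
subdivided, has a foldable map to $T$.
\end{lemma}

\begin{proof}
Map natural vertices equivariantly to vertices, and natural edges to
geodesics, so as to minimize the sum of the image lengths over the
orbits of natural edges. Collapse those of length zero. If a vertex had
only one gate, moving its image one step in that direction would lower
the sum.
\end{proof}

\begin{lemma}[Bounded cancellation, cf.\ \cite{Co}]\label{bcl}
Let $f:S\to T$ be foldable with $T$ proper. Let
$\alpha=\alpha_1\alpha_2\alpha_3$ be a legal segment with $\alpha_1$ and
$\alpha_3$ full. Then every segment whose image contains $f(\alpha)$
contains $\alpha_2$. Moreover
\[f(\alpha)^\pm\subset\alpha_2^\pm\qquad\text{and}\qquad
\alpha^\pm\subset f(\alpha_2)^\pm.\]
\end{lemma}

\begin{proof}
Let $V$ be the number of orbits of edges of $S$, so that $\alpha_1$ and
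$\alpha_3$ have length at least $V$. Under one fold, the image of a
segment lies within $1$ of the geodesic joining its endpoints. Hence
$f([x,y])$ lies within $V-1$ of $[f(x),f(y)]$.

Let $\alpha=[a,b]$, and suppose $f(x)=f(a)$ and $f(y)=f(b)$. Then
$[x,a]$ and $[y,b]$ miss $\alpha_2$, so $[x,y]$ contains $\alpha_2$.
This is the first assertion. Applied to the ray from $a$ to a point of
$f(\alpha)^+$, it gives $f(\alpha)^+\subset\alpha_2^+$. If
$\xi\in\alpha^+$, then $f(b)$ is within $V-1$ of the ray from $f(a)$ to
$\xi$, so this ray contains $f(\alpha_2)$. The minus signs follow by
symmetry.
\end{proof}

\begin{lemma}\label{comb}
Let $S\to U\to T$ be a factorization of a foldable map, and let $T'$ be
adjacent to $T$ in $\FS$. Then there is a foldable composition
$S'\to U'\to T'$ with the following property. The collapse between $T$
and $T'$ lifts to collapses, in the same direction, between $U$ and $U'$
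and between $S$ and $S'$; an edge is collapsed exactly when its image
is.
\end{lemma}

\begin{proof}
If $T'$ is a collapse of $T$, collapse the preimages of the collapsed
edges. A finite collapsed subtree gives a vertex with at least two
gates, because a legal line through it leaves it twice. An infinite one
has nontrivial stabilizer, and gives infinitely many gates.

Suppose instead that $T$ is a collapse of $T'$. Let $v$ be a vertex of
$S$ or $U$. The images in $T$ of the edges at $v$ lift to edges of $T'$,
attached to the subtree that collapses to the image of $v$. Replace $v$
by a copy of the convex hull of the attaching points. If this hull is
not a point, each of its vertices meets either two hull edges, or a hull
edge and an old edge. So there are at least two gates. The map $S\to U$
carries hulls into hulls, and thus induces $S'\to U'$.
\end{proof}

\section{A boundedness condition}

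Let $Y$ be a hyperbolic graph with base vertex $o$. Write $|y|$ for the
distance to $o$ and $(y|y')$ for the Gromov product at $o$. We say that
$Y$ has \emph{property $B_N$} if there is an integer $K\ge1$ such that,
for every integer $D\ge0$, the set of vertices with $|y|\ge D+K$ is
covered by $N$ families of subsets satisfying:
\begin{enumerate}
\item $(y|y')\ge D$ if $y$ and $y'$ lie in the same set;
\item $(y|y')<D+K$ if they lie in different sets of the same family.
\end{enumerate}
For example, every tree has property $B_1$. The following is the annulus
argument of \cite[Theorem 1]{BeF}.

\begin{thm}\label{annuli}
If $Y$ has property $B_N$, then $\as Y\le2N-1$.
\end{thm}

\begin{proof}
Given an integer $r$, put $R=2r+K$ and
$A_m=\{y\mid mR\le|y|<(m+1)R\}$. Cover $A_0$ by itself. For $m\ge1$,
intersect $A_m$ with the sets given by $D=(m-1)R$. By (1), all the
resulting sets have diameter at most $4R$. Two points of $A_m$ at
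distance at most $2r$ have Gromov product at least $mR-r\ge D+K$. By
(2), an $r$-ball therefore meets at most $N$ of the sets in $A_m$. It
meets at most two of the $A_m$.
\end{proof}

\section{Tiles}

In this section constants depend only on $n$ and the stated parameters.
If $d(S,T)$ is large enough, cutting a folding path writes a foldable
map $S\to T$ as a composition of any prescribed number of foldable maps,
each moving at least a prescribed distance. We use this repeatedly.

\begin{lemma}\label{full}
For every $m$, a foldable map $S\to T$ with $d(S,T)$ large enough has an
$m$-full tile.
\end{lemma}

\begin{proof}
\emph{Step 1. Given a natural edge $E$ of $T$, some tile contains $m$
translates of $E$.} If an edge of $T$ has only one preimage, then $S$
and $T$ have a common collapse. So the number of preimages at least
doubles across each factor that moves more than $2$. Thus we may assume
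that an edge $e\subset E$ has more than $3n(m+2)$ preimages. They lie in
different orbits. Hence some tile contains $m+2$ translates of $e$, and
so $m$ translates of $E$.

\emph{Step 2. Given natural edges $E,E'$ of $T$ in different orbits,
some tile contains translates of both.} Suppose not. Color the orbit of
one edge of $E$ red and that of one edge of $E'$ blue. Pull the colors
back to $S$, and collapse all uncolored edges in both trees. Call a
vertex \emph{mixed} if it meets both colors. In each natural edge of $S$
the colored edges, apart from the first and last, have a single color.
So the collapsed source has at most $8n$ orbits of mixed vertices.

Now fold in rounds: perform all possible folds of red edges, then all
possible folds of blue edges, and so on. A round does not change the
splitting obtained by collapsing its color, so it moves at most $2$. If
a round after the first identifies no two mixed vertices, then it
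creates no illegal turn of the other color, and we have reached the
target.

When a fold identifies vertices in different orbits, the new stabilizer
is the free product of the two old ones. When it identifies vertices in
one orbit, the rank of the stabilizer increases by one. Consider the
number of orbits of mixed vertices minus the sum of the ranks of their
stabilizers. It lies in $[-n,8n]$, never increases, and drops whenever
two mixed vertices are identified. So there are at most $9n+2$ rounds,
and $d(S,T)$ is bounded.

\emph{Step 3.} Applying Steps 1 and 2 in successive factors, we obtain a
tile containing translates of one, two, three, and eventually all
natural edges of $T$. Applying Step 1 in one more factor, to a natural
edge with full image, gives an $m$-full tile.
\end{proof}

\begin{prop}\label{cross}
Given $R$ and $m$, a foldable map $S\to T$ with $d(S,T)$ large enough
has a tile that is a concatenation of $m$ full segments, each crossing
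every sphere within distance $R$ of $T$.
\end{prop}

\begin{proof}
We first show, by induction on $R$, that for $d(S,T)$ large every sphere
$s$ within $R$ of $T$ is crossed by some tile. This is trivial for
$R=0$. Otherwise let $T'$ be a neighbor of $T$ within $R-1$ of $s$.
Factor the map as $S\to U\to T$ with both distances large, and apply
Lemma \ref{comb}.

Suppose $T'$ is a collapse of $T$. By induction some tile of $S'\to T'$
crosses $s$. Each natural edge of $S'$ is the image of a subsegment of a
natural edge of $S$. So some tile of $S\to T$ crosses $s$.

Suppose $T$ is a collapse of $T'$. By induction some natural edge $E$ of
$U'$ has a tile crossing $s$. By Lemma \ref{full} some natural edge of
$S'$ has $3$-full image in $U'$. It therefore has a subsegment that
begins and ends with uncollapsed edges and whose image contains a
translate of $E$. This subsegment collapses into a natural edge of $S$,
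and its images in $T'$ and $T$ define the same pair of subsets of
$\partial F$. So again some tile of $S\to T$ crosses $s$.

Finally, factor the map as $S\to U\to T$ so that the above applies to
$U\to T$, this map has a full tile, and $S\to U$ has an $m$-full tile.
The image in $T$ of that $m$-full tile is as required.
\end{proof}

\begin{lemma}\label{cover}
Let $W\to T$ be foldable with $T$ proper. Let
$\alpha=\alpha_1\alpha_2\alpha_3$ be a segment of $T$ such that each
$\alpha_i$ crosses every sphere of $W$. Then every segment of $W$ whose
image contains $\alpha$ is full.
\end{lemma}

\begin{proof}
Let $\beta_i$ be the union of the oriented edges $e$ of $W$ with
$\alpha_i^\pm\subset e^\pm$. It is a full segment and a union of natural
edges. If $e_1\subset\beta_1$ and $e\subset\beta_2$, then
$e_1^-\subset\alpha_2^-\subset e^-$. Let $x,y\in W$ lie over the initial
and terminal points of $\alpha$. It suffices to show that $x$ is behind,
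and $y$ ahead of, every edge of $\beta_2$. By symmetry we treat $x$.

Choose an edge at $x$ whose image is not the first edge of $\alpha$.
Every legal ray starting with this edge ends in $\alpha^-$. Let $\sigma$
be the intersection of these rays. If $x$ were ahead of an edge of
$\beta_2$, then $\sigma$ would contain an edge of every natural edge of
$\beta_1$.

When $\sigma$ passes through a natural vertex, it has only one legal
continuation. So it leaves by the unique edge there that forms a gate by
itself, and this edge is determined by the vertex. If $W$ has $v$ orbits
of natural vertices, then $\sigma$ enters at most $v+1$ orbits of
natural edges. But there are $v+n-1>v+1$ such orbits, a contradiction.
\end{proof}

\begin{prop}\label{fill}
Given $R$ and $m$, the following holds when $d(S,U)$ is large enough.
Let $S\to U\to T$ be a factorization of a foldable map, with $T$ proper.
Then $S\to T$ has a tile $w$ such that, for every foldable $W\to T$ with
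$d(W,U)\le R$, every segment of $W$ whose image contains $w$ is
$m$-full.
\end{prop}

\begin{proof}
By Proposition \ref{cross}, some tile of $S\to U$ consists of $9m$ full
segments, each crossing every sphere within $R+1$ of $U$. Group them in
threes. By Lemma \ref{bcl}, the image in $T$ of each group crosses every
sphere of $W$. Now apply Lemma \ref{cover} to each of the $m$
consecutive triples of groups.
\end{proof}

\section{Depth}

Fix an aligned quotient $\pi:\FS\to Y$ and a Cayley tree $T_0$ of $F$.
From now on $O(1)$ denotes a quantity bounded in terms of $n$ and $\pi$.
The letter $c$ denotes a sufficiently large constant of the same kind,
not always the same one. Take $\pi(T_0)$ as base point, and put
$h(S)=|\pi(S)|$ and $(S|S')=(\pi(S)|\pi(S'))$. Distances between
splittings are still measured in $\FS$. Since $\pi$ is Lipschitz, a
large difference in $h$ forces a large distance.

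A \emph{word} is a segment of $T_0$. When we say that one word contains
another, we allow a translation. A \emph{track} is a splitting $G$,
necessarily proper, together with a foldable map to $T_0$ and a folding
path for that map. Its tiles are words. It \emph{carries} a word if the
word is the image of a legal segment. Every tree on the path of $G$ is
again a track, and carries every word that $G$ carries. By
Lemma \ref{exist}, every splitting is within distance $2$ of a track.

For an integer $0\le j\le h(G)$, let $G_j$ be the last tree on the path
of $G$ with $h\ge j$. Theorem \ref{HM} and alignment show that $h$ is
decreasing along the path up to $O(1)$, and that $h(G_j)=j+O(1)$. If $S$
is within $O(1)$ of the path, then $(S|G)=h(S)+O(1)$. Moreover,
\begin{equation}\label{ft}
\text{if $j\le(G|G')-c$, then $G_j$ is within $O(1)$ of the path of $G'$.}
\end{equation}
Indeed, otherwise $G_j$ would be close to a geodesic from $G$ to $G'$,
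which would give $j\ge(G|G')-O(1)$.

The \emph{depth} $\delta_G(w)$ of a word $w$ is the largest $j$ such
that $w$ contains every tile of $G_j$, or $0$ if there is none. It does
not increase on passing to a subword.

\begin{lemma}\label{depth}
Let $G$ be a track.
\begin{enumerate}
\item If $i\le h(G)-c$, one tile of $G$ contains all the tiles of $G_i$.
Hence $G_j$ has a tile of depth at least $j-O(1)$, and a word of depth
at least $i+c$ contains all the tiles of $G_i$.
\item If $w$ is a union of at most $6n$ subwords, one of them has depth
at least $\delta_G(w)-O(1)$.
\item Let $S$ be a track within $O(1)$ of the path of $G$, and suppose
$\delta_G(w)\ge h(S)+c$. Then every segment of $S$ whose image contains
$w$ is $3$-full.
\item Let $j\le h(G)-c$, and let $H\subset G$ be an invariant union of
natural vertices and of natural edges whose tiles have depth at most
$j$. Then every word in the image of a component of $H$ has depth at
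most $j+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{full}, and (3) from
Proposition \ref{fill}. For (2), Lemma \ref{full} shows that $w$ has
$12n+1$ nonoverlapping subwords of depth at least $\delta_G(w)-O(1)$.
One of these lies in a single member of the union.

For (4), put $i=j+c$, and let $E$ be a natural edge of $G_i$ whose tile
has depth at least $i-O(1)$. A segment of $G_i$ either contains a
translate of $E$ or overlaps at most two translates. So if the image of
$H$ covered $E$, the tile of $E$ would be a union of at most $6n$ words
of depth at most $j$, contrary to (2). Hence the image of $H$ in $G_i$
contains no full segment. Apply (3) with $S=G_i$.
\end{proof}

We now show that depth depends only on a direction in $Y$.

\begin{prop}\label{nest}
For all tracks $G,G'$ and all words $w$,
\[\delta_{G'}(w)\ge\min\{\delta_G(w),(G|G')\}-O(1).\]
\end{prop}

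\begin{proof}
\emph{Step 1. The inequality holds if $G'$ carries $w$.} Let
$j\le\min\{\delta_G(w),(G|G')\}-c$. By \eqref{ft} and
Lemma \ref{depth}(3), a legal lift of $w$ to $G'_j$ is full. So $w$
contains all the tiles of $G'_j$.

Write $G\preceq G'$ if $\delta_{G'}\ge\delta_G-O(1)$ on all words.
Step 1 and Lemma \ref{depth}(1),(2) give the following criterion.
\begin{itemize}
\item[$(*)$] Suppose $d(G,G')=O(1)$ and, for all $j\le h(G)-c$, each
tile of $G_j$ is a union of at most two words carried by $G'$. Then
$G\preceq G'$.
\end{itemize}

\emph{Step 2.} Say that a track $G$ is \emph{adapted} to a sphere $s$ if
$G$ and $s$ are collapses of one proper splitting $\hat G$. We claim
that $G\preceq G'$ whenever both tracks are adapted to $s$.

For a natural vertex $v$ of $s$, let $T_v\subset T_0$ be the minimal
subtree of its stabilizer, which is nontrivial. Suppose first that $T_v$
and $T_{v'}$ are disjoint for adjacent $v,v'$. Join disjoint copies of
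the $T_v$ by copies of the bridges between them, to get a tree that
collapses to $s$. Its map to $T_0$ is locally injective, except that a
bridge may begin with the same segment as a reversed translate. That
segment is less than half of the bridge, and folding it gives a locally
injective map. So $s$ is a sphere of $T_0$. Then $h(G)=O(1)$ and the
claim is trivial. We may therefore assume that
$T_v\cap T_{v'}\ne\emptyset$.

In $\hat G$, replace each subtree that collapses to a natural vertex of
$s$ by its image in $T_0$. Collapse any remaining edges that map to
points. The result is a quotient of $G$ containing edge-disjoint copies
of the $T_v$, which we call \emph{cores}. Fold the edges outside the
cores with one another for as long as possible. We obtain a
factorization $G\to U\to T_0$ with $d(U,s)\le4$. Choose a folding path
for $U$.

The cores of adjacent vertices $v,v'$ are joined in $U$ by a possibly
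trivial segment with no core edges. This segment is legal, so its image
is the union of a word in $T_v$ and a word in $T_{v'}$. By minimality,
the cores and these segments make up $U$, and each is a union of natural
edges. Hence every tile of $U$ is a union of at most two words lying in
trees $T_v$. Also, $U$ carries every word in every $T_v$.

Construct $G'\to U'$ in the same way. By Lemma \ref{full}, for $j$ as in
$(*)$, the tiles of $G_j$, $U_j$ and $U'_j$ lie in tiles of $G$, $U$ and
$G'$ respectively. Tiles of $G$ are carried by $U$, and tiles of $U$ are
unions of at most two words carried by $U'$. So $(*)$ gives
$G\preceq U\preceq U'\preceq G'$.

\emph{Step 3.} Suppose $d(G,G')=O(1)$. Choose a sphere of each vertex on
a geodesic from $G$ to $G'$. Two consecutive spheres are collapses of
one proper splitting, so by Lemma \ref{exist} some track is adapted to
both. Applying Step 2 boundedly many times gives $G\preceq G'$.

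In general, let $j\le\min\{\delta_G(w),(G|G')\}-c$. By \eqref{ft}, $G_j$
is within $O(1)$ of a tree $Z$ on the path of $G'$. So
$\delta_{G'}(w)\ge\delta_Z(w)\ge\delta_{G_j}(w)-O(1)\ge j-O(1)$.
\end{proof}

Conversely, the tiles determine the direction.

\begin{prop}\label{locate}
Let $G$ and $S$ be tracks, and let $h(S)+c\le k\le h(G)-c$. If $S$
carries every tile of $G_k$, then $S$ is within $O(1)$ of the path of
$G$.
\end{prop}

\begin{proof}
Let $Z_1$ be a tree on the path of $S$ that is within $O(1)$ of all
three sides of the triangle with vertices $T_0,G_k,S$. Let $R$ be a
large constant, chosen before $c$, and suppose that $d(S,Z_1)>R$. Take
$Z$ on the path between $S$ and $Z_1$ with $R\le d(Z,Z_1)\le R+2$.

By Lemma \ref{exist}, a proper collapse $\bar G$ of $G_k$ has a foldable
map to $Z$. By Theorem \ref{HM}, a folding path for this map contains a
tree $W$ with $d(W,Z_1)=O(1)$, independently of $R$. Call a segment of
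$Z$ \emph{good} if it is $9$-full and legal for $Z\to T_0$.

\smallskip\noindent\textbf{Claim 1.} Every segment of $W$ whose image in
$Z$ contains a good segment is full.

Group the nine full pieces in threes. The image in $Z_1$ of the middle
piece of each group contains a translate of every tile of $Z\to Z_1$.
For $R$ large, Proposition \ref{cross} shows that this image crosses
every sphere of $W$. By the last inclusion of Lemma \ref{bcl}, so does
the group itself. Now Lemma \ref{cover} gives the claim.

\smallskip\noindent\textbf{Claim 2.} Some tile of $\bar G\to Z$ contains
a good segment.

Let $m$ be large in terms of $n$. We have $h(Z_1)\le k-c+O(1)$, and $Z$
is within $R+O(1)$ of the path of $G_k$. So for $c$ large,
Proposition \ref{fill} gives a natural edge $E$ of $G_k$ whose tile $w$
has only $m$-full lifts to $Z$. Since $S$ carries $w$, there is a legal
lift $\alpha\subset Z$.

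The map $G\to G_k$ has a $3$-full tile. Hence some legal segment of
$G_k$ contains two translates of $E$ with the same orientation. So $E$
lies on the legal axis of some $g\in F$. Choosing the period as short as
possible, we may assume that it has at most $6n$ natural edges.

The axis of $g$ in $T_0$ contains $w$. By Lemma \ref{bcl}, its axis in
$Z$ contains an $(m-2)$-full subsegment $\alpha'$ of $\alpha$. The
length of $\alpha'$ is at most the translation length of $g$ in $T_0$,
hence at most that in $Z$. So $\alpha'$ is covered by the image of two
periods of the axis in $\bar G$, that is, by at most $12n$ tiles of
$\bar G\to Z$. For $m$ large, one of them contains a $9$-full subsegment
of $\alpha'$. This proves the claim.

\smallskip
The good segment of Claim 2 lifts isometrically to $W$, and by Claim 1
the lift is full. So the good segment contains a translate of every tile
of $W\to Z$. For $R$ large, one of these tiles is $9$-full, and is
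therefore good. By Claim 1, a single natural edge of $W$ is full. This
is absurd, so $d(S,Z_1)\le R$.
\end{proof}

The two natural edges that start with an illegal turn have tiles with a
common initial word. We call the longest such word the \emph{overlap} of
the turn. A track $S$ is \emph{$j$-tight} if all its overlaps have
$\delta_S\ge j$.

\begin{prop}\label{tight}
There is an integer $c_0=O(1)$ with the following property. If $G$ is a
track and $0\le j\le h(G)-c_0$, then $G_{j+c_0}\to T_0$ factors through
a $j$-tight track $S$ with $d(S,G_{j+c_0})\le2$ and
$j\le h(S)\le j+2c_0$.
\end{prop}

\begin{proof}
Let $M$ be a large constant, $M_1=(36n^2+4)M$ and $c_0=(3n+1)M_1$.
Replace $G$ by $G_{j+c_0}$, let $f$ be its map to $T_0$, and measure
depth by $\delta_G$. Choose $j_1\in[j,j+(3n-1)M_1]$ so that no tile of
$G$ has depth in $(j_1,j_1+M_1]$. Call a natural edge \emph{long} if its
tile has depth greater than $j_1$. There is at least one long edge. Let
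$H$ be the union of the other natural edges and the natural vertices.

Let $Z$ be a component of $H$. Orient each long edge at $Z$ away from
$Z$, and write its tile as $\rho=\rho^0\rho^1$, where
$\rho^0=\rho\cap f(Z)$. By Lemma \ref{depth}(4), $\rho^0$ has depth at
most $j_1+O(1)$. If $\rho$ and $\sigma$ come from distinct long edges at
$Z$, and $\rho^1,\sigma^1$ share an edge, then $\rho^1\cap\sigma^1$ is
an initial word of both. Edge stabilizers are trivial, so for a given
$\rho$ this happens for at most one $\sigma$ from each orbit of oriented
long edges. Over all $Z$, there are thus at most $36n^2$ orbits of such
intersections. Choose $j_2\in[j_1+M,j_1+M_1-3M]$ so that none has depth
in $(j_2,j_2+M]$.

Let $\rho^2$ be the longest of the intersections $\rho^1\cap\sigma^1$
that have depth at most $j_2$, or the trivial word if there is none. The
word $\rho^0\rho^2$ has depth at most $j_2+O(1)$. By
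Lemma \ref{depth}(2), removing the corresponding parts from both ends of
a long edge leaves a \emph{middle} of depth greater than $j_2+M$. Let
$S$ be obtained by replacing each component $Z'\supset Z$ of the
complement of the open middles by $f(Z')$. Then $f$ factors through $S$,
and $S$ shares a sphere with $G$. This gives the bounds on $d$ and $h$.

We list the illegal turns of $S$. There are none inside $f(Z')$. Suppose
the first edge of the middle of $\rho$ lies in $f(Z')$. Then it lies in
some $\sigma^2$. So $\rho^1\cap\sigma^1$ is longer than $\rho^2$, has
depth greater than $j_2$, and properly contains $\sigma^2$. Write
$\sigma^2=\sigma^1\cap\tau^1$. Then $\sigma^2=\rho^1\cap\tau^1$, so
$\sigma^2\subset\rho^2$, a contradiction.

Hence every illegal turn is formed by two middles, say those of $\rho$
and $\sigma$. Again $\rho^1\cap\sigma^1$ is longer than $\rho^2$, so it
has depth greater than $j_2+M$. The overlap contains either a whole
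middle or all of $\rho^1\cap\sigma^1$ beyond $\rho^2$. So it has depth
at least $j_2+M-O(1)$. By Proposition \ref{nest} it has $\delta_S\ge j$,
for any choice of folding path for $S$.
\end{proof}

\section{A chain condition}

Let $A$ be a free group of finite rank $r\ge0$ acting freely on a set
$I$ with $p<\infty$ orbits, where $|I|\ge2$. A relation $Q$ on pairs of
distinct points of $I$ is \emph{arboreal} if it arises as follows. There
is a tree $\Theta$ with a free $A$-action, containing $I$ equivariantly
as a set of vertices, and an invariant set of \emph{allowed} edges. Two
points are related exactly when the segment between them consists of
allowed edges and has no interior vertex in $I$.

\begin{lemma}\label{chain}
Every intersection of a nonempty family of arboreal relations is
arboreal. There is an integer $\wt(Q)\in[0,3r+2p-3]$ for each arboreal
$Q$, such that $Q\subsetneq Q'$ implies $\wt(Q)<\wt(Q')$.
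\end{lemma}

\begin{proof}
Remove the edges of $\Theta$ that are not allowed, and cut along $I$.
Call the resulting subtrees \emph{pieces}. If a piece contains at least
two points of $I$, call the set $C$ of these points a \emph{clique}. Two
points are related exactly when they lie in a clique. Two cliques share
at most one point, and any set of at least two pairwise related points
lies in a unique clique.

The convex hull of $I$ has a finite quotient graph $\Gamma$. Let $A_C$
be the stabilizer of a clique $C$, and let $\Gamma_C$ be the quotient of
the hull of $C$ by $A_C$. Take one clique from each orbit. Away from the
points of $I$, the graphs $\Gamma_C$ embed disjointly in $\Gamma$. So
there are finitely many of them, say $m$, and each $A_C$ is a free
factor of $A$. Let $r_C$ be its rank and $p_C$ its number of orbits in
$C$. Comparing ranks in $H_1(\Gamma)$ and in $H_1(\Gamma,I/A)$ gives
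\[\sum r_C\le r,\qquad\sum(r_C+p_C-1)\le r+p-1.\]
Define $\wt(Q)=\sum(3r_C+2p_C-3)$. Each term is positive, and
\[\wt(Q)\le 3r+2p-2-m.\]
We claim that $\wt(Q)<3r+2p-3$ unless $I$ is a single clique, in which
case equality holds. This is clear for $m=0$ and for $m\ge2$. For $m=1$,
equality forces $r_C=r$ and $p_C=p$, so that $A_C=A$ and $C=I$.

Suppose $Q\subsetneq Q'$. Every clique of $Q$ lies in a unique clique
$C$ of $Q'$, and the restriction of $Q$ to $C$ is arboreal for $A_C$.
Apply the claim to these restrictions and sum over the orbits of $C$.
This gives $\wt(Q)<\wt(Q')$.

Now let $Q$ and $Q'$ be any arboreal relations, with trees $\Theta$ and
$\Theta'$. In $\Theta$, replace the piece of each clique $C$ by a copy
of $\Theta'$, glued along $C$. Reattach to this copy, equivariantly, the
edges that were attached to the piece and were not allowed. In the copy,
allow the allowed edges of $\Theta'$ that do not meet $I\setminus C$.
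The resulting tree shows that $Q\cap Q'$ is arboreal. Since descending
chains are finite, every intersection is a finite one.
\end{proof}

\section{The free splitting complex}

\begin{thm}\label{main}
Let $n\ge3$. Every aligned quotient $Y$ of $\FS$ has property $B_N$. In
particular $\as Y\le 2N-1$.
\end{thm}

\begin{proof}
Well-order the isomorphism classes of tracks. For a track $G$, let
$\sU_j(G,k)$ be the set of classes of $j$-tight tracks $S$ with
$j\le h(S)\le j+2c_0$ that carry every tile of $G_k$. By
Proposition \ref{tight}, it is nonempty when $j+c_0\le k\le h(G)$.

Suppose $k+c\le\min\{k',(G|G')\}$. By Proposition \ref{nest} and
Lemma \ref{depth}(1), one tile of $G'_{k'}$ contains every tile of
$G_k$. Hence
\begin{equation}\label{mono}
\sU_j(G',k')\subset\sU_j(G,k).
\end{equation}

Let $L$ be an integer much larger than all the constants so far, and put
$K=20nL$. Given $D\ge0$, put $t=D+6nL$. Consider the $N$ pairs $(j,k)$
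of the form
\[j=D+(2a-1)L,\quad1\le a\le3n-2;\qquad
k=t+(2b-1)L,\quad1\le b\le6n-5.\]

\noindent\textbf{Claim.} If $G$ is a track with $h(G)\ge D+K-L$, then
$\sU_j(G,k)=\sU_j(G,k+L)$ for at least one of these pairs.

\smallskip
Assume the claim. For each vertex $y$ with $|y|\ge D+K$, choose a track
$G$ with $\pi(G)$ within $O(1)$ of $y$, and a pair $(j,k)$ as in the
claim. Give $y$ the \emph{color} $(j,k)$ and the \emph{label}
$\min\sU_j(G,k)$. The vertices with a given color and label form one
set, and the sets of one color form one family.

Let $y,y'$ have the same color $(j,k)$, with tracks $G,G'$. Suppose they
have the same label $S$. By Proposition \ref{locate}, $S$ is within
$O(1)$ of both paths. So $(y|y')\ge h(S)-O(1)\ge D$. Suppose on the
other hand that $(y|y')\ge D+K$. Then \eqref{mono} gives
\[\sU_j(G,k)=\sU_j(G,k+L)\subset\sU_j(G',k).\]
The reverse inclusion holds by symmetry, so the labels agree. This is
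property $B_N$, and Theorem \ref{annuli} gives the bound on $\as Y$. It
remains to prove the claim.

\smallskip\emph{The choice of $j$.} Depth will mean $\delta_G$. Let
$f:P\to T_0$ be a $t$-tight track given by Proposition \ref{tight}. It
has at most $3n-3$ orbits of tiles. So for one of our values of $j$, no
tile of $P$ has depth in $(j-L,j+L]$. Fix this $j$. Call a natural edge
of $P$ \emph{long} if its tile has depth greater than $j+L$. There is at
least one. A \emph{switch} is a component of the complement of the open
long edges.

By Proposition \ref{nest}, every overlap of $P$ has depth at least
$t-O(1)>j+L$. So only long edges occur in illegal turns, and $f$ embeds
each switch $Z$. By Proposition \ref{nest} and Lemma \ref{depth}(4)
applied to $P$,
\begin{equation}\label{shallow}
\text{every word in $f(Z)$ has depth at most $j-L+O(1)$.}
\end{equation}

Let $I_Z$ be the set of gates formed by long edges at vertices of $Z$.
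The stabilizer $A_Z$ acts freely on $I_Z$, with finitely many orbits.
There are at least two such gates: either $A_Z$ is nontrivial, or $Z$ is
finite and a legal line through it leaves it twice.

For $\gamma\in I_Z$, take the tile of a long edge in $\gamma$, oriented
away from $Z$. Let $\rho_\gamma$ be its shortest initial word of depth
at least $j+L/2$. Since overlaps are deeper than this, $\rho_\gamma$
does not depend on the edge chosen. The words $\rho_\gamma$ leave $f(Z)$
immediately, along distinct edges. By Lemma \ref{depth}(2) they have
depth at most $j+L/2+O(1)$, and so the two such words at the ends of a
long tile are disjoint.

\smallskip\emph{The relation defined by a track.} Write
$\sU(k)=\sU_j(G,k)$, and let $S\in\sU(t+L)$. By \eqref{mono}, this set
contains all the sets $\sU(k)$ used below. By Lemma \ref{full}, $S$
carries every tile of $P$. By Proposition \ref{locate}, $S$ is within
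$O(1)$ of the path of $G$. This has two consequences.

First, by Proposition \ref{nest}, the overlaps of $S$ have depth at
least $j-O(1)$. By \eqref{shallow}, none of them lies in $f(Z)$.

Second, by Lemma \ref{depth}(3), the legal lifts of $\rho_\gamma$ to $S$
are $3$-full. By Lemma \ref{bcl} they all contain a common vertex
$m_\gamma$, which we may take beyond the first edge. Choose these
vertices equivariantly, once for each $S$. Define a relation $Q_S$ on
each $I_Z$ by
\[(\gamma,\gamma')\in Q_S\iff[m_\gamma,m_{\gamma'}]\text{ is legal in }S.\]
Such a legal segment runs over part of $\rho_\gamma$, then over $f(Z)$,
and then over part of $\rho_{\gamma'}$.

\smallskip\emph{The relation $Q_S$ on $I_Z$ is arboreal.} Allow an edge
of $S$ if it lies on one of these legal segments. We first show that two
allowed edges over $f(Z)$ cannot form an illegal turn. If they did, the
overlap of the turn would leave $f(Z)$ along some edge $q$. A legal
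segment $[m_\gamma,m_{\gamma'}]$ through either edge must follow the
corresponding natural edge until it passes over $q$. So $q$ is the first
edge of some $\rho_\eta$, and both directions of the turn point toward
$m_\eta$. This is impossible in a tree.

Let $R_\gamma$ be the union of the allowed edges lying over
$\rho_\gamma$ but not over its first edge, together with $m_\gamma$.
Every allowed edge over $\rho_\gamma$ lies on a legal segment starting
at $m_\gamma$. So the $R_\gamma$ are subtrees, and they are disjoint.
Collapse each $R_\gamma$ to a vertex named $\gamma$. The result is a
tree $\Theta$ on which $A_Z$ acts freely.

If $(\gamma,\gamma')\in Q_S$, the segment from $\gamma$ to $\gamma'$ in
$\Theta$ is allowed and has no interior vertex in $I_Z$. Conversely,
take an allowed segment from $\gamma$ to $\gamma'$ with no interior
vertex in $I_Z$. The allowed edges of $\Theta$ at a vertex
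$\eta\in I_Z$ are exactly those over the first edge of $\rho_\eta$. So
$[m_\gamma,m_{\gamma'}]$ consists of a legal segment over $\rho_\gamma$,
a path of allowed edges over $f(Z)$, and a legal segment over
$\rho_{\gamma'}$. It has no illegal turn. Thus $Q_S$ is arboreal.

\smallskip\emph{The choice of $k$.} Put $Q(k)=\bigcap_{S\in\sU(k)}Q_S$.
By Lemma \ref{chain}, it is arboreal on each $I_Z$. By \eqref{mono},
$Q(k)\subset Q(k+2L)$. Let $e$ be the number of orbits of long edges,
$r_Z$ the rank of $A_Z$, and $p_Z$ its number of orbits in $I_Z$.
Summing over the orbits of switches, we have $\sum(r_Z-1)=n-1-e$ and
$\sum p_Z\le2e$. So the total weight of $Q(k)$ is at most
\[\sum(3r_Z+2p_Z-3)\le3(n-1)+e\le6n-6.\]
Hence $Q(k)=Q(k+2L)$ for one of our $6n-5$ values of $k$.

Let $S\in\sU(k)$. We must show that $S$ carries each tile of $G_{k+L}$.
Let $\alpha\subset P$ be the image of a natural edge of $G_{k+L}$. The
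map $G_{k+2L}\to G_{k+L}$ has a $3$-full tile, and $G_{k+L}\to P$ has a
full one. So $\alpha$ lies in a segment
\[\beta=e_0u_1e_1\cdots u_le_l\]
contained in the image of a natural edge of $G_{k+2L}$, where the $e_i$
are long edges and each $u_i$ is a possibly trivial path in a switch.
Let $\gamma_i$ and $\gamma_i'$ be the gates of $e_{i-1}$ and $e_i$ at
that switch.

Every member of $\sU(k+2L)$ carries $f(\beta)$, and a legal lift passes
through its vertices $m_{\gamma_i}$ and $m_{\gamma_i'}$. Therefore
\[(\gamma_i,\gamma_i')\in Q(k+2L)=Q(k)\subset Q_S.\]
Lift each $f(e_i)$ legally to $S$. The lift passes through the two
vertices $m_\gamma$ belonging to the ends of $e_i$. Cut the lifts at
these vertices, and join consecutive ones by the legal segments
$[m_{\gamma_i},m_{\gamma_i'}]$. The resulting path maps bijectively to
$f(\beta)$, so $S$ carries $f(\alpha)$.

Thus $\sU(k)\subset\sU(k+L)$. The reverse inclusion is \eqref{mono}, and
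the claim is proved.
\end{proof}

\section{Boundaries, trees and property $A_1$}

A metric space has \emph{capacity dimension} at most $m$ if there is a
$C$ such that, for every small $s>0$, it is covered by $m+1$ families of
sets of diameter at most $Cs$, with distinct sets of one family at least
$s$ apart. This bounds the topological dimension from above. A
hyperbolic space is \emph{visual} if every point is uniformly close to a
uniform quasi-geodesic ray from the base point. Buyalo \cite{Bu} proved
that a visual hyperbolic space whose boundary has capacity dimension at
most $m$ embeds quasi-isometrically in a product of $m+1$ trees.

\begin{cor}
Let $n\ge3$. Then $\as\FS\le N$. Moreover $\FS$ embeds
quasi-isometrically in a product of $N$ trees, and
$\dim\partial\FS\le N-1$.
\end{cor}

\begin{proof}
A visual metric on $\partial\FS$ is comparable to $a^{-(\xi|\eta)}$ for
some $a>1$. Given $D$, choose for each boundary point $\xi$ a vertex $y$
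with $(\xi|y)$ much larger than $D+K$. Assign $\xi$ to a set of property
$B_N$ that contains $y$. This gives $N$ families whose sets have
diameter at most a constant times $a^{-D}$, and are separated within
each family by at least a constant times $a^{-D-K}$. So the capacity
dimension is at most $N-1$.

The group $\Out(F_n)$ acts cocompactly on $\FS$ and contains loxodromic
elements \cite{BF1}, so $\FS$ is visual. Buyalo's theorem gives the
embedding. A product of $N$ trees has asymptotic dimension at most $N$.
\end{proof}

Property $A_1$ is the $\ell^1$ form of Yu's property $A$. We refer to
\cite[Section 5]{BeF} for the definition.

\begin{cor}
Let $n\ge3$. The free splitting, cyclic splitting, maximally cyclic
splitting, free factor and co-surface graphs of $F_n$ have asymptotic
dimension less than $36n^2$ and have property $A_1$.
\end{cor}

\begin{proof}
The last four are aligned quotients of $\FS$ by \cite{Ma}, \cite{Ho},
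\cite{KR} and \cite{DT} respectively, so Theorem \ref{main} applies. A
graph of finite asymptotic dimension has property $A_1$, by the argument
of Higson and Roe \cite{HR} given in \cite[Section 5]{BeF}.
\end{proof}

\begin{remark*}
Let $\Sigma$ be a surface of genus $g\ge2$ with one boundary component.
Its arc graph embeds quasi-isometrically in $\mathcal{S}_{2g}$
\cite{HH}, so it is an aligned quotient under nearest point projection.
The map from the arc graph to the curve graph preserves alignment
\cite{HPW}. So Theorem \ref{main} contains the Bell--Fujiwara theorem
for these surfaces, with a proof that does not use tight geodesics.
\end{remark*}

\section{Some open problems}

The number $N$ in Theorem \ref{main} cannot be replaced by a sublinear
function of $n$. Indeed, for $n\ge4$ the arc graph of a sphere with
$n+1$ holes embeds quasi-isometrically in $\FS$ \cite{Fo}. Its boundary
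contains the ending lamination space \cite{Ph}, which has dimension
$n-3$ \cite{Ga}.

\begin{question}
What is $\as\FS$? Is it bounded by a linear function of $n$?
\end{question}

Our bound is the product of two linear counts, one for $j$ and one for
$k$. A single monotone quantity governing both choices would give a
linear bound, as is known for curve graphs \cite{BB}.

Proposition \ref{nest} attaches a language of words to each point of
$\partial\FS$, much as an ending lamination is attached to a boundary
point of the curve graph.

\begin{question}
Which languages arise in this way?
\end{question}

Finally, Handel and Mosher \cite{HM2} define hyperbolic free splitting
complexes for general free products. Our cancellation arguments use a
base tree with a free action.

\begin{question}
Do these complexes have asymptotic dimension bounded in terms of the
Kurosh rank alone?
\end{question}

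\end{document}
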